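\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nm}{\mathrm{N}}

\title{Zero-cycles of large order on Fano hypersurfaces over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth hypersurface of degree $d\leq n$ in $\mathbb P^n$. By a theorem of Roitman, the geometric torsion order of $X$ divides $d!$. We show that, for $n/d$ bounded, a positive proportion of the hypersurfaces over $\mathbb Q$ attain this bound up to a factor $C^d$, and attain its $p$-primary part exactly for all but $O(\sqrt{d\log d})$ primes $p$. The same estimates hold for a Zariski dense set of hypersurfaces over any field which is not algebraic over a finite field, and for the very general hypersurface in any characteristic. They follow from a divisibility theorem which is valid on open sets of hypersurfaces for a non-archimedean topology.
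\end{abstract}

\section{Introduction}

Let $X$ be a smooth, projective, geometrically integral variety over a field $k$, and let $\bar k$ be an algebraic closure of $k$. For a field $L\supset\bar k$, write $A_0(X_L)$ for the group of zero-cycles of degree zero on $X_L$ modulo rational equivalence. When $X$ is a Fano variety, all these groups are killed by a single integer, which can be read off from the diagonal $\Delta\subset X\times X$ (see \cite{BS}).

\begin{df}\label{deftor}
The (geometric) \emph{torsion order} $\Tor(X)$ is the least integer $T\geq 1$ such that, in the Chow group of $X_{\bar k}\times X_{\bar k}$,
\begin{equation}\label{diag}
T\cdot\Delta=\zeta\times X_{\bar k}+\gamma,
\end{equation}
where $\zeta$ is a zero-cycle and $\gamma$ is supported on $X_{\bar k}\times Z$ for a closed subset $Z\subsetneq X_{\bar k}$.
\end{df}

\begin{rem}\label{basic}
The integer $\Tor(X)$ is the least common exponent of the groups $A_0(X_L)$, and it does not change when $k$ is enlarged (\cite{CL}, Section 1). It is equal to $1$ if $X_{\bar k}$ is retract rational, and it divides the degree of any dominant rational map $\mathbb P^{\dim X}_{\bar k}\dashrightarrow X_{\bar k}$ (see \cite{S21}).
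\end{rem}

From now on let $X\subset\mathbb P^n_k$ be a smooth hypersurface of degree $d\leq n$. We call $X$ \emph{very general} if it has an equation whose coefficients are algebraically independent over the prime field. Using lines with contact of high order, Roitman \cite{Roi} proved that
\begin{equation}\label{roitman}
\Tor(X)\ \text{ divides }\ d!\,;
\end{equation}
a proof over any field is given in \cite{CL}, Section 4. It is natural to ask how far this is from the truth.

Lower bounds have come from the specialization method of Voisin \cite{Vo} and of Colliot-Th\'el\`ene and Pirutka \cite{CTP}. Building on work of Koll\'ar \cite{Ko} and Totaro \cite{To}, Chatzistamatiou and Levine \cite{CL} showed that an odd prime power $q$ divides the torsion order of a very general complex hypersurface if $n\geq 4$ and $d\geq q\lceil (n+1)/(q+1)\rceil$. They also considered the generic hypersurface over its own field of definition, and proved that the corresponding order is divisible by $\operatorname{lcm}(1,\ldots,d)$. For $X$ very general and $d\geq4$, Schreieder \cite{S21} proved that $\Tor(X)$ is divisible by every integer $m\leq d-\log_2(n-1)$ which is invertible in $k$. This was extended to larger dimensions by Lange and Schreieder \cite{LS} and to complete intersections by Lange and Zhang \cite{LZ}. Recently Hotchkiss \cite{Ho} showed that $\Tor(X)>1$ for $X$ very general of degree $d\geq 5$ and of any dimension, in characteristic different from $2$.

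For hypersurfaces, the divisors of $\Tor(X)$ which are found in this way all divide $\operatorname{lcm}(1,\ldots,d)=e^{d+o(d)}$, which is very small compared with $d!$. Moreover, a statement about very general hypersurfaces does not apply to any hypersurface defined over a global field. Our main result produces large powers of primes, and it holds on an open set of equations.

\begin{theo}\label{main}
Let $d\leq n$, $s\geq 1$ and $m_1,\ldots,m_r\geq 2$ be integers such that
$$\sum_{i=1}^r(m_i+2s)\leq d-2 .$$
Assume that $c=\lfloor (n-1)/2^s\rfloor$ is smaller than $r$, and let $N$ be an integer which divides $\prod_{i\in I}m_i$ for every subset $I\subset\{1,\ldots,r\}$ with $r-c$ elements.

Let $\mathcal O$ be a discrete valuation ring with uniformizer $t$ and fraction field $K$, whose residue field has at least $2^sr$ elements. Then there exist a form $G$ of degree $d$ in $n+1$ variables over $\mathcal O$ and an integer $A\geq1$ with the following property: if a smooth hypersurface $X\subset\mathbb P^n_K$ is defined by a form over $\mathcal O$ which is congruent to $G$ modulo $t^A$, then $N$ divides $\Tor(X)$.
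\end{theo}

There is no assumption on the characteristic of $K$ or of its residue field. The form $G$ and the integer $A$ are explicit. Writing $v_p$ for the $p$-adic valuation, we deduce:

\begin{cor}\label{cor}
There is an absolute constant $C$ for which the following holds. Let $2\leq d\leq n$ and put $s=\lceil\log_2n\rceil$. Consider these properties of a smooth hypersurface $X\subset\mathbb P^n$ of degree $d$:
\begin{itemize}
\item[(i)] $m_1\cdots m_r$ divides $\Tor(X)$ for all integers $m_1,\ldots,m_r\geq2$ such that $\sum(m_i+2s)\leq d-2$;
\item[(ii)] $v_p(\Tor(X))=v_p(d!)$ for all primes $p$, with at most $4\sqrt{sd}$ exceptions;
\item[(iii)] $\displaystyle \frac{d!}{\big(C\log_2(2n/d)\big)^d}\leq\Tor(X)\leq d!\,.$
\end{itemize}
All three are satisfied by a positive proportion of the hypersurfaces over $\mathbb Q$, counted by the height of an integral equation. They are satisfied by a Zariski dense set of hypersurfaces over any field which is not algebraic over a finite field, and by every very general hypersurface, in any characteristic.
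\end{cor}

Thus, for $n/d$ bounded, Roitman's bound is sharp up to an exponential factor, already over $\mathbb Q$ and over $\mathbb F_p(t)$. Any unirational parametrization of these hypersurfaces over an algebraic closure has degree at least $d!/e^{O(d)}$. For $d=n=1000$, for instance, the torsion order is divisible by $31^{19}$, whereas $\operatorname{lcm}(1,\ldots,1000)$ only contains $31^2$; and its $211$-primary part is exactly $211^4$.

We do not determine $\Tor(X)$ itself. For small primes our exponents stay below $v_p(d!)$, and the statement is empty when $d<2\log_2n$. For a single factor $m$, invertible in the field, and for $X$ very general, the ranges in \cite{S21} and \cite{LS} are wider than ours. Hypersurfaces over $\mathbb Q$ with $\Tor(X)>1$ were already given in \cite{To}.

The equation $G$ is built from Fermat--Pfister forms. The idea that such a form of degree $m$ makes a symbol divisible by $m$ is due to Schreieder \cite{S19}, \cite{S21}. We substitute $r$ such forms into the equation of a maximally degenerate Calabi--Yau hypersurface, in such a way that the $r$ divisibilities multiply. Tropical degenerations were brought into rationality questions by Nicaise and Ottem \cite{NO}. Instead of specializing $X$ and using unramified cohomology, we attach to zero-cycles on $X$ an integer, defined by a determinant of valuations. This is close in spirit to the tropical version of Mumford's theorem in \cite{SS}, and it is the reason why the characteristic plays no role.

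This invariant is constructed in section \ref{s2}. Theorem \ref{main} is proved in section \ref{s3}, and Corollary \ref{cor} in section \ref{s4}.

\section{Zero-cycles over higher local fields}\label{s2}

\subsection{The function $\omega$}

We write $K_j(L)$ for the Milnor $K$-groups of a field $L$ and $\Nm$ for their norm maps. The tame symbol $\partial$ of a discrete valuation is normalized by $\partial\{\pi,a_2,\ldots,a_j\}=\{\bar a_2,\ldots,\bar a_j\}$, for a uniformizer $\pi$ and units $a_i$.

A \emph{chain of length $h$} on a field $L$ is a sequence of fields $L=L_0,L_1,\ldots,L_h$, together with a discrete valuation on each $L_{j-1}$ with residue field $L_j$. An element of $L^*$ is a \emph{unit of the chain} if it is a unit for the first valuation, its residue is a unit for the second, and so on up to the last one. Choose $\pi_1,\ldots,\pi_h\in L^*$, where $\pi_j$ lifts a uniformizer of $L_{j-1}$. Every $a\in L^*$ is uniquely the product of a monomial $\pi_1^{n_1}\cdots\pi_h^{n_h}$ and of a unit of the chain. The map
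$$\nu:L^*\to\mathbb Z^h,\qquad \nu(a)=(n_1,\ldots,n_h),$$
is a valuation for the lexicographic order. By composing the $h$ tame symbols we get a homomorphism
$$\rho_L:K_h(L)\to K_0(L_h)=\mathbb Z .$$
We say that $L$ is an \emph{$h$-local field} if $L_0,\ldots,L_{h-1}$ are complete. Nothing is required of $L_h$. A finite extension of an $h$-local field is $h$-local in a natural way.

Now let $F$ be an $h$-local field with $h\geq1$. Denote by $v_F$ its first valuation, extended to the finite extensions of $F$. We fix the following data:
\begin{itemize}
\item a projective $F$-variety $X$ and an affine open subset $U\subset X$;
\item generators $g_1,\ldots,g_q$ of the $F$-algebra of regular functions on $U$;
\item invertible functions $z_1,\ldots,z_h$ on $U$.
\end{itemize}
Let $\Omega$ be the set of closed points $P\in U$ such that $v_F(g_j(P))>0$ for all $j$. For a closed point $P$ of $X$ we put
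$$\omega(P)=\begin{cases}\rho_F\,\Nm_{F(P)/F}\{z_1(P),\ldots,z_h(P)\}&\text{if }P\in\Omega,\\ 0&\text{otherwise,}\end{cases}$$
and we extend $\omega$ to zero-cycles by linearity. The function $\omega$ need not respect rational equivalence. Its failure to do so is concentrated on the boundary of $\Omega$, in the following sense.

\begin{df}\label{bdy}
A \emph{boundary point} of $\Omega$ is a point $Q\in U(L)$ over a field $L\supset F$, together with a valuation $\nu:L^*\to\mathbb Z^{h+1}$ for the lexicographic order, with first coordinate $v$, such that
\begin{itemize}
\item[(i)] the restriction of $v$ to $F$ is a positive multiple of $v_F$, and $\nu$ vanishes on the units of the chain of $F$;
\item[(ii)] $\min_j v(g_j(Q))=0$.
\end{itemize}
\end{df}

\begin{prop}\label{inv}
Let $M\geq1$ be an integer. Assume that, for every boundary point $(Q,\nu)$ of $\Omega$, the element
$$\nu(z_1(Q))\wedge\ldots\wedge\nu(z_h(Q))\in\textstyle\bigwedge^h\mathbb Z^{h+1}$$
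is divisible by $M$. Then $\omega$ induces a homomorphism $CH_0(X)\to\mathbb Z/M$.
\end{prop}

\subsection{A lemma about symbols}

We shall use three classical properties of Milnor $K$-theory.
\begin{itemize}
\item[(K1)] For a finite extension of complete discretely valued fields, the tame symbols commute with the norm maps of the fields and of their residue fields (\cite{GS}, Prop. 7.4.1).
\item[(K2)] If $D$ is a normal proper integral curve over a field $k$ and $\beta\in K_j(k(D))$, then $\sum_x\Nm_{k(x)/k}\,\partial_x\beta=0$, the sum being over the closed points of $D$ (\cite{Ros}, Thm. 1.4 and Prop. 2.2).
\item[(K3)] Let $R$ be an excellent normal local domain of dimension $2$, with residue field $\kappa$, and let $\xi\in K_j(\operatorname{Frac}R)$. Then
$$\sum_{\mathfrak p}\sum_x\Nm_{\kappa(x)/\kappa}\,\partial_x\partial_{\mathfrak p}\xi=0,$$
where $\mathfrak p$ runs over the primes of height one of $R$, and $x$ over the closed points of the normalization of $\operatorname{Spec}R/\mathfrak p$ (\cite{Ka}, Prop. 1).
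\end{itemize}

\begin{lem}\label{det}
\begin{itemize}
\item[(i)] If $L$ is a field with a chain of length $h$, then
$$\rho_L\{a_1,\ldots,a_h\}=\det\big(\nu(a_1),\ldots,\nu(a_h)\big).$$
\item[(ii)] If $L$ is $h$-local and $L'/L$ is finite, then $\rho_L\circ\Nm_{L'/L}=[L'_h:L_h]\,\rho_{L'}$.
\end{itemize}
\end{lem}

\begin{proof}
Both sides of (i) are multilinear, so we may assume that each $a_i$ is a unit of the chain or one of the $\pi_j$. Up to sign, the tame symbol commutes with multiplication by a unit. Hence, if some $a_i$ is a unit of the chain, then after $h-1$ tame symbols we are left with a multiple of the class of a unit in $K_1(L_{h-1})$, and both sides vanish. The relation $\{\pi,\pi\}=\{\pi,-1\}$ reduces the case of a repeated $\pi_j$ to this one. In the remaining case the $a_i$ are a permutation of the $\pi_j$, and both sides are equal to its sign.

Part (ii) follows by applying (K1) $h$ times, since the norm on $K_0$ is multiplication by the degree.
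\end{proof}

\subsection{Reciprocity on a model of a curve}

We now prove Proposition \ref{inv}. Let $\iota:Y\to X$ be the normalization of an integral curve in $X$, and let $\varphi\in F(Y)^*$. We have to show that $M$ divides $\omega(\iota_*\operatorname{div}\varphi)$. This integer is zero if $\iota(Y)$ does not meet $U$. Otherwise the $g_j$ and the $z_i$ define rational functions on $Y$, and we can form the symbol
$$\xi=\{\varphi,z_1,\ldots,z_h\}\in K_{h+1}(F(Y)).$$

Let $\mathcal O_F$ be the ring of $v_F$ and let $k=F_1$ be its residue field, which is $(h-1)$-local. Choose a normal, flat and proper model $\mathcal Y$ of $Y$ over $\mathcal O_F$ on which every $g_j$ extends to a morphism $\mathcal Y\to\mathbb P^1_{\mathcal O_F}$. To get one, embed $Y$ in a projective space, take the closure of the graph of $(g_1,\ldots,g_q)$ over $\mathcal O_F$, and normalize. The normalization is finite because $\mathcal O_F$ is complete, hence excellent. Let $S$ be the closed subset of the special fibre on which all the $g_j$ take the value $0$.

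\emph{Horizontal terms.} For a closed point $P$ of $Y$, put
$$a(P)=\rho_F\,\Nm_{F(P)/F}\,\partial_P\xi .$$
The point $P$ specializes to a single closed point of $\mathcal Y$. That point lies in $S$ if and only if every $g_j$ is regular at $P$ with $v_F(g_j(P))>0$. As the $g_j$ generate the algebra of $U$, this happens if and only if $\iota(P)\in\Omega$. For such a point the $z_i$ are units at $P$, so that $\partial_P\xi=\ord_P(\varphi)\{z_1(P),\ldots,z_h(P)\}$. By the projection formula,
\begin{equation}\label{horiz}
\omega(\iota_*\operatorname{div}\varphi)=\sum_{P\text{ specializing into }S}a(P).
\end{equation}

\emph{Vertical terms.} For an irreducible component $D$ of the special fibre and a closed point $x$ of its normalization, put
$$b(D,x)=\rho_k\,\Nm_{k(x)/k}\,\partial_x\partial_D\xi .$$

Let $y$ be a closed point of the special fibre. Apply (K3) to the local ring of $\mathcal Y$ at $y$, and then apply $\rho_k\circ\Nm_{k(y)/k}$. The normalization of the closure of a point $P\in Y$ is the spectrum of the valuation ring of $F(P)$, so (K1) shows that the contribution of $P$ is $a(P)$. We obtain
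$$\sum_{P\mapsto y}a(P)+\sum_{(D,x)\mapsto y}b(D,x)=0 .$$
Add these relations over all closed points $y\in S$; only finitely many terms are nonzero. If $D\subset S$, then all the points $x$ of its normalization occur, and their total contribution is zero by (K2). By (\ref{horiz}) we are left with
$$\omega(\iota_*\operatorname{div}\varphi)=-\sum_{D\not\subset S}\ \sum_{x\text{ above }S}b(D,x).$$

Fix a pair $(D,x)$ in this sum. The valuations $\ord_D$ and $\ord_x$, followed by the chain of the $(h-1)$-local field $k(x)$, form a chain of length $h+1$ on $L=F(Y)$. Let $\nu$ be its valuation and let $Q\in U(L)$ be given by the generic point of $Y$. Condition (i) of Definition \ref{bdy} holds by construction. The $g_j$ are regular at the image of $x$, so $\ord_D(g_j)\geq0$ for all $j$. They do not all vanish on $D$, since $D\not\subset S$. Thus $(Q,\nu)$ is a boundary point. By Lemma \ref{det}, the integer $b(D,x)$ is a multiple of
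$$\rho_L(\xi)=\det\big(\nu(\varphi),\nu(z_1),\ldots,\nu(z_h)\big),$$
and this determinant is divisible by $M$ by assumption. \qed

\section{Proof of the theorem}\label{s3}

We keep the notation of Theorem \ref{main}, and we identify forms of degree $d$ with polynomials of degree at most $d$ on $\mathbb A^n\subset\mathbb P^n$.

\medskip\noindent\textbf{The equation.} Put $b=n-1-rs$. The assumptions imply $b\geq r$. We name the $n$ affine coordinates
$$y,\qquad u_{ij}\quad(1\leq i\leq r,\ 1\leq j\leq s),\qquad x_1,\ldots,x_b .$$
For $1\leq i\leq r$ and $\alpha\in\{0,1\}^s$, choose elements $\lambda_{i\alpha}\in\mathcal O$ whose residues are pairwise distinct, and set
$$\ell_{i\alpha}=x_1+\lambda_{i\alpha}x_2+\ldots+\lambda_{i\alpha}^{b-1}x_b,\qquad u_i^\alpha=u_{i1}^{\alpha_1}\cdots u_{is}^{\alpha_s}.$$
By the Vandermonde formula, any $b$ of the $\ell_{i\alpha}$ form a basis of the $\mathcal O$-module of linear forms in $x_1,\ldots,x_b$. Define
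\begin{equation}\label{fi}
f_i=x_i+\sum_{\alpha\in\{0,1\}^s}t\,u_i^\alpha\,\ell_{i\alpha}^{\,m_i}\qquad(1\leq i\leq r).
\end{equation}
Let $h=r(s+1)+1$, let $z_1,\ldots,z_h$ be the polynomials $y$, $u_{ij}$, $f_i$, and let $\mu=z_1\cdots z_h$. Let $\mathcal M$ be the following set of Laurent monomials in the $z$'s:
$$y,\qquad y^{-1},\qquad y^{-1}u_{ij},\qquad y^{-1}u_{ij}^{-1},\qquad y^{-1}f_i^{-1}.$$
In each of them the exponent of $y$ is $\pm1$. We put
$$G=\mu\Big(1-t\sum_{\chi\in\mathcal M}\chi\Big),\qquad B=2s+2,\qquad A=dB+3h+1 .$$
Then $G$ is a polynomial over $\mathcal O$. Since $\deg f_i\leq m_i+s$, we have
$$\deg G\leq\deg\mu+1\leq 2+\sum_{i=1}^r(m_i+2s)\leq d .$$
Let $X\subset\mathbb P^n_K$ be a smooth hypersurface of degree $d$ with affine equation $G+t^AH=0$, where $H$ has degree at most $d$ and coefficients in $\mathcal O$. Put $T=\Tor(X)$.

\medskip\noindent\textbf{The field.} The relation (\ref{diag}) holds over some finite extension $K'$ of $K$. Letting it act on zero-cycles, we get
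\begin{equation}\label{const}
T\cdot[P]=\zeta_F\quad\text{in }CH_0(X_F)
\end{equation}
for every field $F\supset K'$ and every $P\in X(F)$. Indeed $\gamma$ acts by zero, because on a smooth variety a zero-cycle can be moved away from $Z$. Here $\zeta$ is a zero-cycle on $X_{K'}$.

Extend the valuation to $K'$. Let $\pi$ be a uniformizer, $\kappa$ the residue field and $e$ the ramification index. There is a complete discretely valued extension $F$ of $K'$ with uniformizer $\pi$ and with residue field
$$F_1=\kappa((\varepsilon_1))\cdots((\varepsilon_{h-1}))$$
(\cite{Ma}, Thm. 29.1). It is an $h$-local field. The units of the valuation ring of $K'$, and in particular $t/\pi^e$, are units of its chain.

Let $U\subset X_F\cap\mathbb A^n_F$ be the open set where $\mu\neq0$. Its algebra is generated by the functions
$$t^Bw\quad(w\text{ one of the }n\text{ coordinates}),\qquad t^3/z_j\quad(1\leq j\leq h),$$
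which we take as $g_1,\ldots,g_q$. Together with $z_1,\ldots,z_h$, they define $\Omega$ and $\omega$ as in section \ref{s2}.

\begin{lem}\label{key}
For every boundary point $(Q,\nu)$ of $\Omega$, the element $W=\nu(z_1(Q))\wedge\ldots\wedge\nu(z_h(Q))$ is divisible by $eN$.
\end{lem}

\begin{proof}
We omit $Q$ from the notation and write $\Gamma=\mathbb Z^{h+1}$. Let $v$ be the first coordinate of $\nu$, rescaled so that $v(t)=1$. Note that $v(a)<v(a')$ implies $\nu(a)<\nu(a')$, and that $\nu(t)=e\,\nu(\pi)$. Condition (ii) of Definition \ref{bdy} says that
\begin{equation}\label{box}
v(w)\geq-B\ \text{ for every coordinate }w,\qquad v(z_j)\leq3\ \text{ for every }j,
\end{equation}
and that at least one of these inequalities is an equality.

The equation of $X$ can be written
$$1-\sum_{\chi\in\mathcal M}t\chi+t^AH/\mu=0 .$$
By (\ref{box}) we have $v(t^AH/\mu)\geq A-dB-3h>0$. So the minimum of $\nu$ on the terms $1$ and $t\chi$ is attained at least twice. If $\nu(\chi)=\nu(\chi')$ for two distinct monomials of $\mathcal M$, then the $\nu(z_j)$ are linearly dependent and $W=0$. We may therefore assume that $\nu(t\chi)\geq0$ for all $\chi\in\mathcal M$, with equality for some $\chi_0$. As $y$ has exponent $\pm1$ in $\chi_0$, we obtain
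\begin{equation}\label{wedge}
W=\pm\,\nu(t)\wedge W_1\wedge\ldots\wedge W_r,\qquad W_i=\nu(f_i)\wedge\nu(u_{i1})\wedge\ldots\wedge\nu(u_{is}).
\end{equation}

The inequalities $v(t\chi)\geq0$ give
$$|v(y)|\leq1,\qquad |v(u_{ij})|\leq2,\qquad v(f_i)\leq2 .$$
Hence an equality in (\ref{box}) can only occur for one of the coordinates $x_j$, and $\min_jv(x_j)=-B$.

Let $I$ be the set of indices $i$ such that $v(\ell_{i\alpha})=-B$ for some $\alpha$. Since any $b$ of the forms $\ell_{i\alpha}$ are a basis over $\mathcal O$, at most $b-1$ of them satisfy $v(\ell_{i\alpha})>-B$. Each index outside $I$ accounts for $2^s$ such forms. Thus $I$ has at least $r-c$ elements.

Let $i\in I$, and denote by $\tau_\alpha=t\,u_i^\alpha\ell_{i\alpha}^{\,m_i}$ the terms of the sum in (\ref{fi}). As $m_i\geq2$, we have
$$\min_\alpha v(\tau_\alpha)\leq1+2s-2B=-B-1<v(x_i).$$
There are two cases.
\begin{itemize}
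\item[(a)] The minimum of the $\nu(\tau_\alpha)$ is attained for a single $\alpha$. Then $\nu(f_i)=\nu(\tau_\alpha)$, so that
$$\nu(f_i)-\nu(t)-\nu(u_i^\alpha)\in m_i\Gamma .$$
We can replace the factor $\nu(f_i)$ in (\ref{wedge}) by this element without changing $W$.
\item[(b)] The minimum is attained for two indices $\alpha\neq\alpha'$. Then
$$\sum_j(\alpha_j-\alpha'_j)\,\nu(u_{ij})\in m_i\Gamma .$$
One of the coefficients $\alpha_j-\alpha'_j$ is $\pm1$. Replacing the corresponding factor $\nu(u_{ij})$ in (\ref{wedge}) by this element changes $W$ at most by a sign.
\end{itemize}
In both cases only one factor of $W_i$ is modified, and the modification uses only $\nu(t)$ and the other factors of $W_i$. So we can carry it out for all $i\in I$ at once. Since $\nu(t)\in e\Gamma$, it follows that $W$ is divisible by $e\prod_{i\in I}m_i$, hence by $eN$.
\end{proof}

By Proposition \ref{inv}, we get a homomorphism $\omega:CH_0(X_F)\to\mathbb Z/eN$. It remains to evaluate it on the two sides of (\ref{const}).

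\begin{lem}\label{point}
There is a point $P\in X(F)$ with $\omega(P)=\pm e$.
\end{lem}

\begin{proof}
Give to the $h-1$ coordinates $u_{ij}$, $x_1,\ldots,x_r$ values in $\mathcal O_F$ which lift $\varepsilon_1,\ldots,\varepsilon_{h-1}$, and put $x_j=0$ for $j>r$. Then $f_i\equiv x_i$ modulo $t$. The elements
$$\mu'=\prod u_{ij}\prod f_i,\qquad \theta=1+\sum(u_{ij}+u_{ij}^{-1})+\sum f_i^{-1}$$
are units of $\mathcal O_F$, because their residues are nonzero Laurent polynomials in the $\varepsilon_j$. Put $y=ty'$. After division by $t$, the equation of $X$ becomes
$$\mu'\,(y'-\theta-t^2y'^{\,2})+t^{A-1}H=0 .$$
By Hensel's lemma it has a solution $y'\in\mathcal O_F$ with the same residue as $\theta$. This gives a point $P\in U(F)$. Its coordinates are integral and $v_F(z_j(P))\leq v_F(t)$ for all $j$, so $P\in\Omega$.

For the valuation $\nu$ of the chain of $F$, the vectors $\nu(u_{ij})$ and $\nu(f_i)$ form a basis of $\{0\}\times\mathbb Z^{h-1}$, and the first coordinate of $\nu(y)$ is $e$. Lemma \ref{det} gives $\omega(P)=\pm e$.
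\end{proof}

On the other hand, $\omega(\zeta_F)=0$. Indeed, let $P'\in\Omega$ be a point in the support of $\zeta_F$. The elements $z_j(P')$ are algebraic over $K'$. The valuation $\nu$ of the $h$-local field $F(P')$ sends $K'^*$ to $\mathbb Z\,\nu(\pi)$, so all the $\nu(z_j(P'))$ lie on the line $\mathbb Q\,\nu(\pi)$. As $h\geq2$, their determinant vanishes, and $\omega(P')=0$ by Lemma \ref{det}.

Relation (\ref{const}), for the point of Lemma \ref{point}, now gives $Te\equiv0$ modulo $eN$. Therefore $N$ divides $T$, and Theorem \ref{main} is proved. \qed

\begin{rem}
The size of the residue field was only used to choose the $\lambda_{i\alpha}$. If $2^s\geq n$, one can instead let $\ell_{i\alpha}$, for each $i$, run through all the coordinates $x_1,\ldots,x_b$, with repetitions. Then $I=\{1,\ldots,r\}$ in the proof of Lemma \ref{key}. So in this case the theorem holds with $N=m_1\cdots m_r$ over every discrete valuation ring.
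\end{rem}

\section{Proof of the corollary}\label{s4}

Fix $2\leq d\leq n$. Let us call an integer $N\geq1$ \emph{admissible} if it satisfies the numerical assumptions of Theorem \ref{main} for some choice of $s$ and $m_1,\ldots,m_r$. There are only finitely many such choices, hence finitely many admissible integers. Let $T_{d,n}$ be their least common multiple, with $T_{d,n}=1$ if there are none.

\begin{prop}\label{exist}
The integer $T_{d,n}$ divides $\Tor(X)$ for a positive proportion of the hypersurfaces of degree $d$ in $\mathbb P^n_{\mathbb Q}$, for a Zariski dense set of hypersurfaces over any field which is not algebraic over a finite field, and for every very general hypersurface.
\end{prop}

\begin{proof}
Let $R$ be $\mathbb Z$ or a polynomial ring in one variable over $\mathbb F_p$. It has maximal ideals with arbitrarily large residue field. Assign one of them to each admissible $N$, in such a way that these ideals are distinct and that Theorem \ref{main} applies to the corresponding localizations of $R$. By the Chinese remainder theorem, there are a nonzero ideal $J\subset R$ and a form $G_0$ over $R$ such that $T_{d,n}$ divides $\Tor(X)$ whenever $X$ is smooth and is defined by a form congruent to $G_0$ modulo $J$.

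As $J$ is infinite, this congruence class is Zariski dense in the space of forms over any field containing $R$. The same is true of the set of its smooth members. A field which is not algebraic over a finite field contains such a ring $R$. For $R=\mathbb Z$, the congruence class has positive density, and the singular forms have density zero. This proves the first two statements.

For the last one, let $k_0$ be the algebraic closure of the prime field. Let $H$ be a form of degree $d$ whose coefficients $a_\beta$ are independent indeterminates. For an admissible $N$, apply Theorem \ref{main} to $K=k_0(a_\beta)(t)$ with its $t$-adic valuation, choosing the $\lambda_{i\alpha}$ of section \ref{s3} in $k_0$. Then $G$ has coefficients in $k_0[t]$, so the coefficients of $G+t^AH$ are algebraically independent over $k_0$. This form defines a smooth hypersurface whose torsion order is divisible by $N$. By Remark \ref{basic}, all very general hypersurfaces of a given characteristic have the same torsion order.
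\end{proof}

Now let $X$ be any smooth hypersurface such that $T_{d,n}$ divides $\Tor(X)$. We check that it has the three properties of Corollary \ref{cor}.

\medskip\noindent\textbf{Property (i).} For $s=\lceil\log_2n\rceil$ we have $c=0$ in Theorem \ref{main}, so $m_1\cdots m_r$ is admissible.

\medskip\noindent\textbf{Property (ii).} By (\ref{roitman}) we have $v_p(\Tor(X))\leq v_p(d!)$, and both sides vanish for $p>d$. Put $p_0=\sqrt{(2s+2)d}$ and let $p_0<p\leq d$. Then $p^2>d$, so $v_p(d!)$ is equal to $r=\lfloor d/p\rfloor$, and $1\leq r<d/p_0$. If $r(p+2s)\leq d-2$, then $p^r$ divides $\Tor(X)$ by (i). Otherwise
$$\frac dr-2s-2<p\leq\frac dr,$$
and for a given $r$ this leaves at most $2s+2$ values of $p$. The number of exceptional primes is therefore at most
$$p_0+(2s+2)\frac d{p_0}=2\sqrt{(2s+2)d}\leq4\sqrt{sd}.$$

\medskip\noindent\textbf{Property (iii).} The upper bound is (\ref{roitman}). For the lower bound we let the parameter $s$ of the theorem depend on the prime. Put $\lambda=\log_2(2n/d)\geq1$, and for a prime $p\leq d$ put
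$$s_p=\Big\lceil\log_2\frac{p^2n}{d}\Big\rceil,\qquad r_p=\Big\lfloor\frac{d-2}{p+2s_p}\Big\rfloor,\qquad c_p=\Big\lfloor\frac{n-1}{2^{s_p}}\Big\rfloor .$$
Then $s_p\leq2\log_2p+\lambda$ and $c_p\leq d/p^2$. If $r_p>c_p$, the integer $p^{\,r_p-c_p}$ is admissible: take $r_p$ integers $m_i$, all equal to $p$. So in all cases
$$v_p(\Tor(X))\geq r_p-c_p\geq\frac d{p+2s_p}-2-\frac d{p^2}.$$
We also have $v_p(d!)\leq d/(p-1)\leq d/p+2d/p^2$, and
$$\frac1p-\frac1{p+2s_p}\leq\min\Big(\frac1p,\frac{2s_p}{p^2}\Big)\leq\frac{4\log_2p}{p^2}+\min\Big(\frac1p,\frac{2\lambda}{p^2}\Big).$$
Combining these inequalities, we get
$$v_p(d!)-v_p(\Tor(X))\leq2+d\,\frac{3+4\log_2p}{p^2}+d\,\min\Big(\frac1p,\frac{2\lambda}{p^2}\Big).$$
Multiply by $\log p$ and sum over $p\leq d$. The estimates of Chebyshev and Mertens give
$$\sum_{p\leq d}\log p=O(d),\qquad\sum_{p\leq2\lambda}\frac{\log p}p=\log\lambda+O(1),\qquad\sum_{p>2\lambda}\frac{\log p}{p^2}=O(1/\lambda),$$
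and the series $\sum_p(\log p)^2/p^2$ converges. Hence
$$\log\frac{d!}{\Tor(X)}\leq d\log\lambda+O(d),$$
with an absolute implied constant. This is the lower bound in (iii). \qed

\begin{thebibliography}{CTP}

\bibitem[BS]{BS} S. Bloch and V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem[CL]{CL} A. Chatzistamatiou and M. Levine, \emph{Torsion orders of complete intersections}, Algebra Number Theory \textbf{11} (2017), 1779--1835. Sections are numbered as in arXiv:1605.01913.

\bibitem[CTP]{CTP} J.-L. Colliot-Th\'el\`ene and A. Pirutka, \emph{Hypersurfaces quartiques de dimension 3 : non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 371--397.

\bibitem[GS]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem[Ho]{Ho} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

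\bibitem[Ka]{Ka} K. Kato, \emph{Milnor $K$-theory and the Chow group of zero cycles}, Contemp. Math. \textbf{55}, Part I (1986), 241--253.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[LS]{LS} J. Lange and S. Schreieder, \emph{On the rationality problem for low degree hypersurfaces}, arXiv:2409.12834.

\bibitem[LZ]{LZ} J. Lange and G. Zhang, \emph{Torsion order and irrationality of complete intersections}, arXiv:2510.24258.

\bibitem[Ma]{Ma} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[NO]{NO} J. Nicaise and J. C. Ottem, \emph{Tropical degenerations and stable rationality}, Duke Math. J. \textbf{171} (2022), 3023--3075.

\bibitem[Roi]{Roi} A. A. Roitman, \emph{Rational equivalence of zero-dimensional cycles}, Mat. Zametki \textbf{28} (1980), 85--90.

\bibitem[Ros]{Ros} M. Rost, \emph{Chow groups with coefficients}, Doc. Math. \textbf{1} (1996), 319--393.

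\bibitem[S19]{S19} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem[S21]{S21} S. Schreieder, \emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 241--270.

\bibitem[SS]{SS} N. Sheridan and I. Smith, \emph{Lagrangian cobordism and tropical curves}, J. Reine Angew. Math. \textbf{774} (2021), 219--265.

\bibitem[To]{To} B. Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. \textbf{29} (2016), 883--891.

\bibitem[Vo]{Vo} C. Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\end{thebibliography}

\end{document}
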